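\documentclass[11pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\newcommand{\E}{\mathbb E}
\newcommand{\bG}{\mathbf G}
\newcommand{\cG}{\mathcal G}
\newcommand{\fa}{\mathfrak a}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ud}{\,\mathrm d}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Bulk and soft-edge universality for singular values of products of non-Gaussian random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Liu, Wang and Zhang proved that the singular values of a product of a fixed number of complex Ginibre matrices have sine statistics in the bulk and Airy statistics at the soft edge. We prove this for products of $M$ independent $n\times n$ matrices with i.i.d.\ complex subgaussian entries, for every depth $M=o(n)$ and at fixed energy. Only the first two moments are matched to the Gaussian. When $M/n\to\gamma\in(0,\infty)$ we obtain the crossover processes known for Ginibre products, as conjectured by Akemann, Burda and Kieburg. In this regime the entry distribution leaves one trace, an explicit shift of the bulk proportional to the fourth cumulant.
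\end{abstract}

\section{Introduction and statement of the main results}

\subsection{Products of random matrices}

Let $\chi$ be a subgaussian complex random variable with
\[
\E\chi=\E\chi^2=0,\qquad \E|\chi|^2=1,\qquad\text{and put}\quad \kappa=\E|\chi|^4-2 .
\]
It may be discrete, and its third moments need not vanish. Let $X_1,\dots,X_M$ be independent $n\times n$ matrices whose entries are independent copies of $\chi/\sqrt n$, where $M=M(n)\ge2$. We study
\[
Y_M=X_M\cdots X_1
\]
through the logarithms $x_1\ge\dots\ge x_n\ge-\infty$ of the eigenvalues of $Y_M^*Y_M$. The numbers $x_i/2M$ are the finite-time Lyapunov exponents.

For Gaussian $\chi$ the model is determinantal \cite{AKW,KZ}. Liu, Wang and Zhang \cite{LWZ} found the sine and Airy kernels for fixed $M$. Akemann, Burda and Kieburg \cite{ABK} and Liu, Wang and Wang \cite{LWW} then discovered a transition governed by $M/n$. In particular, \cite{LWW} proves the Airy limit for $M=o(n)$, the sine limit at bounded distance from the edge on the logarithmic scale, and crossover limits for $M\asymp n$. Rectangular Ginibre and truncated unitary factors are treated in \cite{Gu,GL}, and Ahn \cite{Ahn} proved the edge crossover for general right-unitarily invariant factors. All these results use unitary invariance. It is conjectured in \cite{ABK}, with numerical support, that the limits hold for non-Gaussian entries too.

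Less is known without invariance. For growing $M$ there are results on the global law \cite{HJ} and on the norm of $Y_Mv$ for a fixed vector $v$ \cite{HN}. For fixed $M$, the complex eigenvalues are universal under a four-moment condition \cite{KOV}. Knowles and Yin \cite{KY} proved edge universality for a random matrix times a deterministic one. Guionnet, Huang and Wang \cite{GHW}, using \cite{BH}, proved bulk universality for a fixed noncomposite polynomial in independent Wigner matrices, outside finitely many energies. The methods of \cite{KY,GHW} may well adapt to our model when $M$ is fixed, but they do not address growing depth.

\subsection{The correlation kernel in the Gaussian case}

For Gaussian $\chi$, by \cite[Proposition 5.1]{KZ}, the $x_i$ form a determinantal process with kernel
\begin{equation}\label{kernel}
K_n(x,y)=\sum_{m=0}^{n-1}\frac{e^{xm}}{\Phi'(m)}\int_{\Re s=\sigma}\frac{\Phi(s)e^{-ys}}{s-m}\frac{\ud s}{2\pi i},\qquad
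\Phi(s)=\frac{\Gamma(s+1)^{M+1}}{n^{Ms}\,\Gamma(s-n+1)},
\end{equation}
for any $\sigma>-1$. The two crossover kernels are
\begin{align*}
K^{\rm bulk}_\gamma(x,y)&=\sum_{m\in\mathbb Z}e^{xm-\gamma m^2/2}\int_{i\mathbb R}e^{\gamma s^2/2-ys}\,\frac{\sin\pi(s-m)}{\pi(s-m)}\frac{\ud s}{2\pi i},\\
K^{\rm edge}_\gamma(x,y)&=\int_{1+i\mathbb R}\frac{\ud s}{2\pi i}\oint\frac{\ud t}{2\pi i}\,\frac{\Gamma(t)}{\Gamma(s)}\frac{e^{\gamma s^2/2-ys}}{e^{\gamma t^2/2-xt}}\frac1{s-t},
\end{align*}
where the $t$-contour encircles $0,-1,-2,\dots$ positively in $\Re t<1$; see \cite{ABK,LWW}.

\subsection{Limiting mean density}

Let $\mu_M$ be the Fuss--Catalan law. Its transform $g_*=\int z(z-\lambda)^{-1}\mu_M(\mathrm d\lambda)$ solves $g_*^{M+1}=z(g_*-1)$. We use the following parametrization \cite[Section 1.3]{LWZ}: for $0<\varphi<\pi/(M+1)$,
\begin{equation}\label{param}
w=\frac{\sin(M+1)\varphi}{\sin M\varphi}e^{i\varphi},\qquad e^{x_0}=\frac{w^{M+1}}{w-1},\qquad \rho=\frac n\pi\Im w .
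\end{equation}
Then $g_*=\bar w$ at $z=e^{x_0}+i0$, and $\rho/n$ is the density of $\log\lambda$ at $x_0$ under $\mu_M$. The modulus $|w|$ increases from $0$ to $1+1/M$ as $x_0$ increases from $-\infty$ to the soft edge
\[
x_+=\log\frac{(M+1)^{M+1}}{M^M}.
\]
We say that $x_0$ is in the \emph{$\varepsilon$-bulk} if $\varepsilon\le|w|\le1+1/M-\varepsilon$. From $|w|=\cos\varphi+\sin\varphi\cot M\varphi$ one sees that in the $\varepsilon$-bulk
\begin{equation}\label{bulkfacts}
\Im w\asymp\frac1M,\qquad x_0\ge-CM,\qquad\text{and}\quad \rho=\frac nMe^{x_0/M}(1+o(1))\ \text{ if }M\to\infty .
\end{equation}

\subsection{Statement of the main results}

Point processes converge in distribution for the vague topology, as $n\to\infty$.

\begin{thm}[Bulk universality]\label{thm:bulk}
Suppose that $M/n\to0$ and that $x_0=x_0(n)$ is in the $\varepsilon$-bulk for a fixed $\varepsilon>0$. Then the points $\rho\,(x_i-x_0)$ converge to the determinantal process with kernel $\sin\pi(x-y)/\pi(x-y)$.
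\end{thm}

\begin{thm}[Soft edge universality]\label{thm:edge}
Suppose that $M/n\to0$. Then the points $M^{-1}(2(M+1)n^2)^{1/3}(x_i-x_+)$ converge to the determinantal process with the Airy kernel.
\end{thm}

\begin{thm}[Critical depth]\label{thm:crit}
Suppose that $M/n\to\gamma\in(0,\infty)$.
\begin{enumerate}
\item[(a)] Let $j=j(n)$ be integers with $j/n\to u\in(0,1)$, let $\psi=\Gamma'/\Gamma$, and put
\[
x_0=(M+1)\psi(j+1)-\psi(n-j)-M\log n-\kappa\gamma(1-u).
\]
Then the points $x_i-x_0$ converge to the determinantal process with kernel $K^{\rm bulk}_{\gamma/u}$.
\item[(b)] The points $x_i-\log n+\gamma/2$ converge to the determinantal process with kernel $K^{\rm edge}_\gamma$.
\end{enumerate}
\end{thm}

The mean spacing in (a) is $\gamma/u$. The term $\kappa\gamma(1-u)$ is thus of the order of one spacing, and with the Gaussian centring the limit is in general a translate of the Gaussian one.

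\subsection{About the proof}

We replace the factors by Gaussian ones in the manner of Lindeberg; see \cite{TV,EYY}. Replacing a factor in the middle of a long product is difficult, because its neighbours are exponentially ill-conditioned. However, a Gaussian factor commutes in law with the rest of the product, as far as singular values are concerned \cite{IK}. Each factor can therefore be moved to the far right once it has been replaced, and we only ever replace the leftmost one. One replacement changes local statistics by about $1/M$, which is not quite summable. Its leading part is a dilation, and we cancel it by adjusting the variance of the Gaussian. A fourth-cumulant shift also occurs for sparse matrices \cite{LS}, and our self-consistent control of the error is in the spirit of \cite{KY}.

This argument gains a power of $M$. It suffices at the edge for all $M$, and in the bulk once $M$ exceeds a power of $\log n$. For shallower products we view $X_M$ as a slightly taller matrix with some rows deleted. We show that deleting these rows is as good as deleting a Haar-random subspace. The resulting corner is determinantal \cite{Me}, and we analyse it by steepest descent, as was done for Gaussian convolutions in \cite{Jo,EPRSY}.

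Section~\ref{sec:main} proves the theorems, assuming three lemmas that are proved in Section~\ref{sec:lemmas}. Section~\ref{sec:final} lists what remains open.

\section{Proofs of the main theorems}\label{sec:main}

\subsection{Notation and three lemmas}

Fix a large constant $\Lambda$ with $M\le\Lambda n$. Put $L=\log n$, $\delta=\min(M/n,1)$ and $\av A=n^{-1}\tr A$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability at most $e^{-cL^2}$. We write $A\prec B$, or $A=O_\prec(B)$, if $|A|\lesssim L^CB$ w.o.p. Implicit constants may depend on $\chi,\varepsilon,\Lambda$ and on test functions. Exponents of $L$ are absolute, except in Section~\ref{sec:shallow}.

An $n\times n$ matrix $X$ is \emph{admissible} if its entries are independent, the $\sqrt nX_{ij}$ are uniformly subgaussian, $\E X_{ij}=\E X_{ij}^2=0$, and $n\E|X_{ij}|^2=1+O(1/n)$. An \emph{admissible product} is a product of $M$ independent admissible matrices, written
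\[
Y=XB,\qquad B=X'B' .
\]
We allow the leftmost factor $X$ to have $N$ rows with $|N-n|\le\sqrt n$, and up to two entries that vanish identically.

Let $\zeta=x+i\eta$ with $0<\eta\le\pi$, let $z=e^\zeta$ and $R=(Y^*Y-z)^{-1}$. Except in $X',B'$ and on indices and parameters, a prime denotes $\partial_\zeta$. Define
\[
h=\tr Y^*YR=\sum_i\frac1{1-e^{\zeta-x_i}},\qquad g=1-\frac hn=-z\av R,\qquad a=-\Im g=\frac1n\sum_iP_\eta(x-x_i),
\]
where $P_\eta(y)=\sin\eta/(2\cosh y-2\cos\eta)$. Put
\[
\bG=\begin{pmatrix}BRB^*&BRY^*\\YRB^*&YRY^*-I\end{pmatrix}=\begin{pmatrix}\cG&*\\ *&-G\end{pmatrix}.
\]
The indices $j,j'$ refer to the first block and $i,i'$ to the second. Note that $\av G=g+(N-n)/n$.

We have $\Im\bG\ge0$ and $|\lambda-z|^2=(\lambda-|z|)^2+4\lambda|z|\sin^2(\eta/2)$. Hence, for $\eta\le\eta_1\le1$,
\begin{gather}
\frac{\eta}{\eta_1}\Im\bG(x+i\eta_1)\lesssim\Im\bG(x+i\eta)\lesssim\frac{\eta_1}{\eta}\Im\bG(x+i\eta_1),\label{mono}\\
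\eta\,|u^*\bG'v|\lesssim(u^*\Im\bG\,u)^{1/2}(v^*\Im\bG\,v)^{1/2}.\label{ward}
\end{gather}
For $1\le\eta\le\pi$, \eqref{ward} holds with its right side evaluated at $x+i$. The same inequalities hold with $h$ in place of $\bG$. Moreover $a(x+i\eta)\asymp a(y+i\eta)$ if $|x-y|\lesssim\eta\le1$. By interlacing, a perturbation of $Y$ of rank $r$ changes $g$ by $O(r/n\eta)$.

We have $\bG=\diag(B,I)\,\mathcal H^{-1}\diag(B^*,I)$ with $\mathcal H=\left(\begin{smallmatrix}-z&Y^*\\Y&-I\end{smallmatrix}\right)$. Suppose that a change of $Y$ adds $U\Theta U^*$ to $\mathcal H$, with $\Theta$ Hermitian. Put $m=U^*\mathcal H^{-1}U$ and $W=(1+m\Theta)^{-1}$. The new values of $m$ and $h$ satisfy
\begin{equation}\label{pert}
\begin{gathered}
\hat m=Wm,\qquad \Im\hat m=W(\Im m)W^*,\qquad \hat m'=Wm'(1+\Theta m)^{-1},\\
\hat h=h-\partial_\zeta\log\det(1+\Theta m).
\end{gathered}
\end{equation}

Finally, with $C_1$ a large absolute constant, let
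\begin{gather*}
\mathcal D=\{-\Lambda M\le x\le n,\ L^{C_1}/n\le\eta\le\pi\},\qquad \alpha(x)=(1-e^{x/M})_+,\\
\Psi=(n\eta)^{-1/2},\qquad \vartheta=M^{-1/8}+\Psi^{1/2},\qquad \bar a=a+\Psi^2+\eta e^{-M}.
\end{gather*}
A perturbation of bounded rank changes $\bar a$ by at most a bounded factor.

\begin{lem}\label{lem:local}
For an admissible product the following hold w.o.p., simultaneously for all $\zeta\in\mathcal D$.
\begin{enumerate}
\item[(a)] $a\lesssim1$, $|g|+|g|^{-1}\lesssim L$, $G_{ii'}=g\delta_{ii'}+O_\prec(\Psi)$ and $\cG_{jj'}=(g^{-1}-1)\delta_{jj'}+O_\prec(\Psi)$.
\item[(b)] If $\eta\le1$, all entries of $\Im\bG$ and $\eta\bG'$ are $O_\prec(\bar a)$.
\item[(c)] $g=\av{z(z-gB^*B)^{-1}}+O_\prec\big(\Psi/\min(1,\eta+|\arg g|)\big)$. This also holds for $M=1$, $B=I$.
\item[(d)] If $\eta\le1$, then $\bar a$, $g-1+\alpha(x)$, $\bG_{ij}$ and $\bG_{ji}$ are $O_\prec(\vartheta)$.
\end{enumerate}
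\end{lem}

Our observables have the form
\begin{equation}\label{obs}
S=\Re\int h\ud\nu,\qquad\text{where}\quad\int\frac{|\mathrm d\nu|}\eta\lesssim1.\qquad\text{We put}\quad \fa=\int\bar a\,\frac{|\mathrm d\nu|}{\eta}.
\end{equation}
Here $\nu$ is a complex measure supported in $0<\eta\le1$. Always $|S|\lesssim n$.

\begin{lem}\label{lem:dec}
Let $\supp\nu\subset\mathcal D$, $\theta=\max_{\supp\nu}\vartheta$ and $j\ne j'$, and let $F_1$ be bounded and Lipschitz. Let $\Omega$ be an event of overwhelming probability on which $\eta|\cG'_{jj'}|\le n$ on $\supp\nu$. Then
\[
\Big|\E\Big[1_\Omega F_1(S)\int\cG'_{jj'}\ud\nu\Big]\Big|\lesssim L^C\theta\,\E\fa+n^{-10}.
\]
\end{lem}

\begin{lem}\label{lem:gauss}
Let $\chi$ be Gaussian.
\begin{enumerate}
\item[(a)] Let $M\to\infty$ and $\varepsilon\le e^{x/M}\le1-\varepsilon$. Then $K_n(x,x)\lesssim1/\delta$.
\item[(b)] Theorem~\ref{thm:bulk} holds if $M\to\infty$, and Theorem~\ref{thm:crit}(a) holds.
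\item[(c)] If $\ell=\delta^{2/3}$ and $|x-x_+|\lesssim\ell$, then $\E[n\ell\,a(x+i\ell)]\lesssim1$.
\end{enumerate}
\end{lem}

\subsection{Comparison with Ginibre products}

\begin{prop}\label{prop}
There is an absolute constant $C_2$ with the following property. Let $|x_0|\le\Lambda M/2$, $\delta\le\ell\le1$, $n\ell\ge L^{2C_1}$ and $\alpha=\alpha(x_0)$. Let $\E^G$ refer to the product of $M$ independent complex Ginibre matrices with entries of variance $(1-\kappa\alpha/n)/n$. Suppose that
\[
\E^G[n\ell\,a(x_0+i\ell)]\lesssim1,\qquad \Delta:=L^{C_2}M^{-1/8}(\delta/\ell+\ell)\to0 .
\]
Then, uniformly for real $f$ with bounded support and bounded $C^2$ norm,
\[
(\E-\E^G)\exp\Big(i\sum_lf\Big(\frac{x_l-x_0}{\ell}\Big)\Big)=O\big(\Delta+(n\ell)^{-1/2}\big).
\]
\end{prop}

\begin{proof}
\emph{Step 1: observables.} Let $f_\ell=f((\cdot-x_0)/\ell)$ and $\tilde f=(f_\ell+i\eta\,\partial_xf_\ell)\phi(\eta/\ell)$. Here $\phi$ is an even smooth cutoff, equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$. The difference $(1-e^{\zeta-y})^{-1}-(y-\zeta)^{-1}$ is analytic for $|\eta|\le1$. So the Helffer--Sj\"ostrand formula reads
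\[
\sum_lf_\ell(x_l)=\frac2\pi\Re\int_{\eta>0}h\,\bar\partial\tilde f\ud x\ud\eta,\qquad |\bar\partial\tilde f|\lesssim\eta/\ell^2 .
\]
For $\eta<\ell/2$ the real part of the integrand is $-\frac12\eta\,\partial_x^2f_\ell\,\Im h$. By \eqref{mono}, discarding the strip $\eta<\eta_0\le\ell/2$ causes an error
\begin{equation}\label{cut}
O\big((\eta_0/\ell)\,n\ell\,a(x_0+i\ell)\big).
\end{equation}
Take $\eta_0=(\ell/n)^{1/2}$. What remains is an observable \eqref{obs}. The quantity $n\ell\,a(x_0+i\ell)$ is another one, with $\nu$ a point mass. In both cases $\supp\nu\subset\mathcal D$, we have $\vartheta\lesssim\theta:=M^{-1/8}$ and $\alpha(x)=\alpha+O(1/M)$ on $\supp\nu$, and \eqref{mono} gives
\begin{equation}\label{fa}
\fa\lesssim L\,\frac{1+n\ell\,a(x_0+i\ell)}{n\ell}+\ell e^{-M}.
\end{equation}

\emph{Step 2: hybrids.} Let $\Gamma$ be a Ginibre matrix and $B$ an independent square matrix. Then $\Gamma B$ and $B\Gamma$ have singular values with the same law. Indeed, by invariance of $\Gamma$ we may take $B$ diagonal and nonnegative, and then we take adjoints.

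Let $\Gamma_1,\Gamma_2,\dots$ be the Ginibre matrices of the proposition, and put $Y^{(m)}=X_m\cdots X_1\Gamma_1\cdots\Gamma_{M-m}$. If we replace the entries of $X_m$ one at a time by Gaussian ones, we arrive at a matrix whose singular values have the same law as those of $Y^{(m-1)}$. Thus $Mn^2$ replacements lead from $Y_M$ to the Gaussian product. Each is made in the leftmost factor of an admissible product, which we call a hybrid.

Let $F$ have bounded derivatives of orders $1,\dots,7$. We claim that each replacement changes $\E F(S)$ by
\begin{equation}\label{onestep}
O\big(n^{-2}L^C\theta\,\E\fa+n^{-8}\big).
\end{equation}
All matrices used to prove this differ from the current hybrid in one row, so their values of $\fa$ are comparable.

\emph{Step 3: terms of even order.} Regard $S$ as a function of the entry $t=X_{ij}$, and evaluate all other quantities at $t=0$. By \eqref{pert},
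\begin{equation}\label{St}
S(t)=S-\Re\int\partial_\zeta\log\big[(1+t\bG_{ji})(1+\bar t\bG_{ij})+|t|^2D\big]\ud\nu,\qquad D=-\bG_{ii}\bG_{jj}.
\end{equation}
Let $\Omega$ be the event that, on $\supp\nu$, the numbers
\[
\bG_{jj}-\frac\alpha{1-\alpha},\quad \bG_{ii}+1-\alpha,\quad \bG_{ij},\quad \bG_{ji},\quad \bar a
\]
have modulus at most $L^C\theta$, and the four corresponding entries of $\eta\bG'$ have modulus at most $L^C\bar a$. This event is independent of $t$ and holds w.o.p.\ by Lemma~\ref{lem:local}. On it $D=\alpha+O(L^C\theta)$. We may restrict to $\Omega$ and to $|t|\le L/\sqrt n$.

Every nonconstant Taylor coefficient of $F(S(t))$ in $t,\bar t$ is a finite sum of terms. A term is $F^{(r)}(S)$ times a product of $r\ge1$ integrals against $\nu$, or their conjugates. Each integrand is a monomial in the entries of $\bG$ with exactly one factor differentiated. Each integral is $O(L^C\fa)$, and $\fa\lesssim L^C\theta$. Call a term \emph{negligible} if it is $O(L^C\theta\fa)$. This is so if $r\ge2$, or if it contains an undifferentiated off-diagonal entry.

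The remainder after order four is $O(|t|^5L^C\fa)$, which is acceptable since $n^{-1/2}\lesssim\theta$. The terms in $t,\bar t,t^2,\bar t^2$ have mean zero. For the two laws of $t$, the moments $\E|t|^2$ differ by $O(n^{-2})$ and the fourth moments are $O(n^{-2})$. So negligible terms of order two or four contribute at most \eqref{onestep}. A monomial of even order has an even number of off-diagonal factors. The only other terms of these orders therefore come from $\log(1+|t|^2D)$. After averaging over $t$ they give
\[
-F^{(1)}(S)\,\Re\int D'\,\big(\E|t|^2-D\,\E|t|^4\big)\ud\nu .
\]
We may replace the undifferentiated $D$ by $\alpha$. For \emph{both} laws of $t$,
\[
\E|t|^2-\alpha\,\E|t|^4=\frac1n-\frac{(2+\kappa)\alpha}{n^2}+O(n^{-3}).
\]
Hence these terms cancel up to \eqref{onestep}.

\emph{Step 4: terms of order three.} Let $T$ be a third-order coefficient multiplied by $1_\Omega$, viewed as a function of the rest $\xi$ of the $i$th row. Changing the sign of a whole row does not change $S$, and $\Omega$ is invariant under $\xi\mapsto-\xi$. Thus $T(-\xi)=-T(\xi)$, and $2\E T=\E T(\xi)-\E T(-\xi)$.

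We estimate this difference by changing the signs of the entries $u=X_{ij'}$, $j'\ne j$, one at a time. All intermediate matrices are admissible. At $t=u=0$, Lemma~\ref{lem:local} holds w.o.p.\ for the $3\times3$ block with indices $j,j',i$. If the exponent in the definition of $\Omega$ is large enough, \eqref{pert} shows that $1_\Omega=1$ on this event for all $|u|\le L/\sqrt n$. We may therefore expand $T$ in $u$. The first two moments of $u$ and $-u$ agree, and the remainder after order three contributes $O(n^{-2}L^C\E\fa)$.

The coefficients of order three in $t$ and three in $u$ have the structure described in Step 3. In each term, both $j$ and $j'$ occur exactly three times as an index. A non-negligible term has $r=1$ and at most one off-diagonal factor, namely the differentiated one. By parity this factor must be $\cG'_{jj'}$ or $\cG'_{j'j}$. The diagonal factors can be replaced by constants with negligible error. Lemma~\ref{lem:dec} then bounds the expectation of the coefficient by $L^C\theta\,\E\fa+n^{-10}$. Summing over $j'$ gives
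\[
|\E T|\lesssim n^{-1/2}L^C\theta\,\E\fa+n^{-9}.
\]
Since $\E|t|^3\lesssim n^{-3/2}$, this proves \eqref{onestep}.

\emph{Step 5: summation.} Let $u_*$ be $1$ plus the maximum of $\E[n\ell\,a(x_0+i\ell)]$ over all hybrids. By \eqref{fa} and \eqref{onestep}, $\E F(S)$ varies by $O(\Delta u_*)$ along the whole chain. Taking $S=n\ell\,a(x_0+i\ell)$ and $F(S)=S$ gives $u_*\lesssim1+\Delta u_*$, so $u_*\lesssim1$. Now take $F(S)=e^{iS}$ with the first observable of Step 1, and use \eqref{cut}.
\end{proof}

\subsection{The soft edge, and the bulk for deep products}

Fix $C_0>\max(8C_2,2C_1)$. By passing to subsequences we may assume that either $M\ge L^{C_0}$ or $M<L^{C_0}$ for all $n$. Recall that point processes converge if their characteristic functionals converge for smooth compactly supported $f$. For determinantal processes this follows from locally uniform convergence of the kernels, up to conjugation.

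\begin{proof}[Proof of Theorems \ref{thm:edge} and \ref{thm:crit}(b)]
Apply Proposition~\ref{prop} with $x_0=x_+$ and $\ell=\delta^{2/3}$, so that $\alpha=0$. Its first hypothesis is Lemma~\ref{lem:gauss}(c). We have $\Delta\lesssim L^{C_2}M^{-1/8}\delta^{1/3}$, which tends to $0$ in both ranges of $M$. It remains to know the statements for Gaussian $\chi$. The required kernel limits are \cite[Theorem 1.2]{LWZ} for fixed $M$, \cite[Theorem 1.3(2)]{LWW} for $M\to\infty$ with $M/n\to0$, and \cite[Theorem 1.2(1)]{LWW} for $M/n\to\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:crit}(a), and of Theorem \ref{thm:bulk} for $M\ge L^{C_0}$]
Take $\ell=\delta$. Under $\E^G$ the points are those of the standard Ginibre product, translated by
\[
M\log(1-\kappa\alpha/n)=-\kappa\alpha M/n+O(\delta/n).
\]
Lemma~\ref{lem:gauss}(a) applies within distance $2L^2$ of $x_0$. The points at distance more than $L^2$ contribute $O(ne^{-L^2})$ to $n\ell\,a(x_0+i\ell)$. So the first hypothesis of Proposition~\ref{prop} holds, and clearly $\Delta\to0$. Now use Lemma~\ref{lem:gauss}(b). In Theorem~\ref{thm:bulk} the translation is absorbed in the choice of $x_0$. In Theorem~\ref{thm:crit}(a) it tends to $-\kappa\gamma(1-u)$.
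\end{proof}

\subsection{The bulk for shallow products}\label{sec:shallow}

We now prove Theorem~\ref{thm:bulk} for $M<L^{C_0}$. Exponents of $L$ may depend on $C_0$ here, so that $M\prec1$ and $\delta\prec1/n$. Put $k=\lfloor n^\beta\rfloor$ and $q=n^{\beta_1}$, where $0<\beta\ll\beta_1\ll1$ are constants.

\subsubsection{A local law}

We claim that every admissible product satisfies
\begin{equation}\label{ll}
g=\bar w+O_\prec(\Psi+n^{-1/3})\qquad\text{for }|\zeta-x_0|\le n^{-1/3},\ \eta\ge n^{-1+\beta/2}.
\end{equation}

Let $|x-x_0|\le n^{-1/3}$. By \eqref{param} and \eqref{bulkfacts}, $\mathrm dw/\mathrm dx_0=w(w-1)/(Mw-M-1)$ is bounded in the bulk. So the density of $\log\lambda$ under $\mu_M$ is $\gtrsim1/M$ on some interval $[x,x+c]$. It follows that $-\Im g_*\gtrsim1/M$ for $\eta\le\pi/2$, and $1-\Re g_*\gtrsim1/M$ for $\eta\ge\pi/2$. The equation for $g_*$ gives $|g_*|\asymp1$. Thus, for all $\eta$,
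\begin{equation}\label{nondeg}
|g_*|\asymp1,\qquad |1-g_*|\gtrsim1/M,\qquad \eta+|\arg g_*|\gtrsim1/M,\qquad |M+1-Mg_*|\gtrsim1 .
\end{equation}
In particular $g_*'$ is bounded, and it suffices to prove $g-g_*\prec\Psi$.

Let $g_m(z)$ be the function $g$ for the product of the $m$ rightmost factors, so that $g_0(z)=z/(z-1)$. Lemma~\ref{lem:local}(c) says that $g_m(z)=g_{m-1}(z/g_m(z))$, up to the stated error. We apply it only at points comparable in modulus to $z_m^*=g_*^{m+1}/(g_*-1)$. These lie in the domain $\mathcal D$ for $m$ factors if $\Lambda$ is large.

First let $\eta=\pi$. Then $z_m^*=g_*z_{m-1}^*<0$ and $g_0(z_0^*)=g_*$. The map $y\mapsto y-g_{m-1}(z_m^*/y)$ has slope at least $1$ for $y>0$. Hence
\[
|g_m(z_m^*)-g_*|\le|g_{m-1}(z^*_{m-1})-g_*|+O_\prec(n^{-1/2}),
\]
and so $g-g_*\prec n^{-1/2}$.

Next suppose that $|g-g_*|\le n^{-\beta/8}$ at some $\zeta$. Define $z_M=z$, $y_m=g_m(z_m)$ and $z_{m-1}=z_m/y_m$. Since $\arg z_m-\pi<\arg y_m\le0$, the arguments of the $z_m$ increase as $m$ decreases and stay in $(0,\pi]$. By \eqref{nondeg} they are $\gtrsim1/M$ for $m<M$. Lemma~\ref{lem:local}(c) and downward induction give $y_m-y_{m-1}\prec\Psi$ for all $m$. Therefore
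\[
z=\frac{y_0}{y_0-1}\prod_{m=1}^My_m=\frac{g^{M+1}}{g-1}\big(1+O_\prec(\Psi)\big).
\]
By \eqref{nondeg}, the logarithmic derivative of $y^{M+1}/(y-1)$ at $g_*$ has modulus $\gtrsim1$, and its derivative is $O_\prec(1)$ nearby. So $g-g_*\prec\Psi\le n^{-\beta/4}$. Continuity in $\eta$ now proves \eqref{ll}.

\subsubsection{From deleted rows to a random corner}

Add $k$ independent rows, with the same law as the others, to $X_M$. Call the resulting product $\tilde Y$; it has $N=n+k$ rows. For an $N\times k$ matrix $U$ of rank $k$, let $H_U$ be the compression of $\tilde Y\tilde Y^*$ to the orthogonal complement of the range of $U$. If $U$ consists of coordinate vectors, the spectrum of $H_U$ has the law of that of $Y_M^*Y_M$. We show that $U$ can be replaced by an independent Gaussian matrix.

Use the observable $S$ from Step 1 of Proposition~\ref{prop}, with $\ell=\delta$ and $\eta_0=\delta k^{-2}$. By Lemma~\ref{lem:local}(a), \eqref{mono} and interlacing, every $H_U$ has $n\delta\,a(x_0+i\delta)\prec k$. So the error \eqref{cut} is $O_\prec(1/k)$, and it suffices to compare $\E e^{iS}$.

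We need a derivative bound. Let $r\in\{k,2q\}$, and let $\mathcal A$ be the block $G$ or $\cG$ of an admissible product. Let $V$ be an independent matrix with at most $r$ columns. Assume that its entries are independent and centred, with $\E V_{il}^2=0$ and $\E|V_{il}|^2=v_i$, and are uniformly subgaussian after normalization. Assume also that $\sum v_i=1+o(1)$ and $\max v_i\le r^{-C_3}$, with $C_3$ a large absolute constant. Consider
\begin{equation}\label{SV}
S=S_0-\Re\int\partial_\zeta\log\det\big(A_0+T^*V^*\mathcal AVT\big)\ud\nu,
\end{equation}
where $S_0$ does not depend on $V$, $A_0\in\{0,I\}$, and $T$ is an isometry. Then w.o.p.\ the derivatives of $e^{iS}$ of orders at most four in the entries of any one row of $V$ are at most $r^C$. This holds for all values of these entries of modulus at most $L\max v_i^{1/2}$, and $C$ is absolute.

To see this, set that row to zero. At height $\eta=r^4/n$, Lemma~\ref{lem:local}(a) and \eqref{ll} give $\mathcal A=bI+O_\prec(r^{-2})$ entrywise, with $|\Im b|\gtrsim1/M$. By the Hanson--Wright inequality \cite{RV}, $V^*\mathcal AV=b\sum v_i+O_\prec(1/r)$ in norm. So $\Im V^*\mathcal AV$ is definite, with eigenvalues of modulus $\gtrsim1/M$. By \eqref{mono} their moduli are at least $r^{-7}$ on $\supp\nu$, so the matrix in \eqref{SV} has an inverse of norm at most $r^7$. By \eqref{mono} and \eqref{ward}, the entries of $\mathcal A$ and $\eta\mathcal A'$ are at most $r^7$ on $\supp\nu$. The entries of $\mathcal AV$, $V^*\mathcal A$ and $V^*\mathcal AV$, and $\eta$ times their derivatives, are then at most $r^8$ w.o.p. Restoring the row perturbs these matrices by a negligible amount, and the bound follows.

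Now let $\epsilon_1,\dots,\epsilon_N$ be independent Bernoulli variables with mean $q/N$, and let $\mathcal S=\{i:\epsilon_i=1\}$. Then $q/2\le|\mathcal S|\le2q$ w.o.p. Let $\gamma_i$ be independent standard Gaussian row vectors in $\mathbb C^k$. Let $U_1$ have rows $\epsilon_i\gamma_i/\sqrt q$, and let $U_2$ have rows $\gamma_i/\sqrt N$.

\emph{From coordinate vectors to $U_1$.} Condition on $\mathcal S$ and on a matrix $U$ supported on the rows in $\mathcal S$. Let $Z$ consist of the rows of the leftmost factor indexed by $\mathcal S$. Let $h^\circ$ and $\cG^\circ$ refer to $\tilde Y$ with these rows deleted. Then $H_U$ has
\[
h=h^\circ-\partial_\zeta\log\det(I+T^*Z\cG^\circ Z^*T),
\]
where $T$ is an isometry onto the orthogonal complement of the range of $U$ in $\mathbb C^{\mathcal S}$. This is \eqref{SV} with $V=Z^*$. Replace the $n$ rows of $V$ one at a time by Gaussian ones. Two moments match, so $\E e^{iS}$ changes by $O(q^Cn^{-1/2})$. For Gaussian $Z$ the law of $T^*Z$ does not depend on $T$. Hence $U_1$ and $k$ coordinate vectors in $\mathcal S$ give the same $\E e^{iS}$, up to $O(q^Cn^{-1/2})$.

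\emph{From $U_1$ to $U_2$.} Let $\tilde h$ and $\tilde G$ refer to $\tilde Y$. By the Schur complement formula, $H_U$ has
\[
h=\tilde h-\partial_\zeta\log\det(U^*\tilde GU).
\]
This is \eqref{SV} with $V=U$. Replace the rows of $U_1$ one at a time by those of $U_2$. Conditionally on the $\epsilon_i$, the assumptions on $V$ hold w.o.p.\ at each stage. Unconditionally, the two rows have equal moments up to order three, and fourth moments $O(1/Nq)$. So $\E e^{iS}$ changes by $O(k^C/q)$.

Both errors tend to zero if we choose first $\beta_1$ and then $\beta$ small enough.

\subsubsection{The kernel of the corner}

Condition on $\tilde Y$ satisfying \eqref{ll}. Let $a_1,\dots,a_N$ be the eigenvalues of $e^{-x_0}\tilde Y\tilde Y^*$. We may perturb them by $n^{-10}$ to make them distinct, since this moves the eigenvalues of any compression by at most as much. The range of $U_2$ is Haar distributed. By Metcalfe \cite[Section 1.4]{Me}, the eigenvalues of $e^{-x_0}H_{U_2}$ are then determinantal with kernel
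\[
\mathcal K(u,v)=\sum_{a_l>u}\frac{(a_l-u)^{k-1}}{(k-1)!}\,\partial_v^k\prod_{m\ne l}\frac{v-a_m}{a_l-a_m}.
\]
(For $v>u$ the formula in \cite{Me} is minus the sum over $a_l<u$. This is the same, because the full sum vanishes by Lagrange interpolation.)

Let $u,v=1+O(\delta)$. Put $P(t)=\prod(t-a_l)$, $E(t)=P(t)(t-u)^{-k}$ and $s(t)=\sum(a_l-t)^{-1}$. We have $s(t)=-(ng+k)/t$ with $z=e^{x_0}t$. So \eqref{ll} gives
\begin{equation}\label{s}
s(t)=-n\bar w+O(nk^{-1/3})\qquad\text{for }|t-1|\le n^{-1/2},\ \Im t\ge\eta_1:=k^{3/4}/n .
\end{equation}
By Rouch\'e's theorem, $E$ has a critical point $t_0=u-k/s_0$ with $s_0=s(t_0)=-n\bar w+O(nk^{-1/3})$. Put $\omega=(t-u)/(t_0-u)$. Integrating \eqref{s}, and using Cauchy's estimate for $|\omega-1|\le c/M$, we get
\begin{equation}\label{E}
\log\frac{E(t)}{E(t_0)}=k(\omega-1-\log\omega)+O\big(k^{2/3}M|\omega-1|^2\big)
\end{equation}
for $\Im t\ge\eta_1$ and $|\omega|\le CM^2$. The function $\Im t\,\Im s(t)$ increases with $\Im t$. So for $0<\Im t<\eta_1$ we have
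\begin{equation}\label{P}
0\le\log|P(\Re t+i\eta_1)|-\log|P(t)|\lesssim k^{3/4}\log(\eta_1/\Im t).
\end{equation}

Let $\mathcal C$ be the circle $|t-u|=|t_0-u|$. Let $\mathcal T$ consist of the segment $0\le\omega\le CM^2$, the vertical half-line above its endpoint, and the mirror images of these, oriented downwards. On the part of $\mathcal C$ with $0\le\Im t<\eta_1$ we have $|\omega-1|\gtrsim1/M$. Hence \eqref{E} and \eqref{P} give, in the upper half-plane,
\[
\log\Big|\frac{E(t)}{E(t_0)}\Big|\le-\frac k4|\omega-1|^2\ \text{ on }\mathcal C,\qquad
\log\Big|\frac{E(t)}{E(t_0)}\Big|\ge\frac k2(\omega-1-\log\omega)\ \text{ on the segment}.
\]
At the end of the segment $\Im t\,\Im s(t)\ge2k$, if $C$ is large. This persists on the half-line, where $|E|$ therefore grows at least like $(\Im t)^k$.

Write $\partial_v^k$ as a Cauchy integral over $\mathcal C$, and the sum over $l$ as an integral over $\mathcal T$. The pole at $t=p$ can be integrated explicitly, and we obtain
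\[
\mathcal K(u,v)=\frac{1}{2\pi i(u-v)}\Big[\Big(\frac{p-u}{p-v}\Big)^k\Big]_{p=\bar t_0}^{p=t_0}
+\frac k{(2\pi i)^2}\oint_{\mathcal C}\int_{\mathcal T}\frac{E(p)}{E(t)}\Big(\frac{p-u}{p-v}\Big)^k\frac{\mathrm dt\,\mathrm dp}{(p-v)(t-u)(p-t)} .
\]
On the upper half of $\mathcal C$,
\[
\Big(\frac{p-u}{p-v}\Big)^k=\exp\Big(\frac{(u-v)s_0}{\omega(p)}+O\Big(\frac{n^2(u-v)^2}k\Big)\Big),\qquad |(u-v)s_0|\lesssim M .
\]
The contours cross at right angles and $|t_0-u|\asymp k/n$. So the second term of $\mathcal K$ is $O(e^{(u-v)\Re s_0}nk^{-1/2})$. Since $\Im(-n\bar w)=\pi\rho$ and $\rho\asymp n/M$, we conclude that
\[
e^{n(u-v)\Re w}\,\frac{\mathcal K(u,v)}\rho=\frac{\sin\pi\rho(u-v)}{\pi\rho(u-v)}+o(1)
\]
uniformly. As $\log u=u-1+O(\delta^2)$, this completes the proof of Theorem~\ref{thm:bulk}.\qed

\section{Proofs of Lemmas \ref{lem:local}, \ref{lem:dec} and \ref{lem:gauss}}\label{sec:lemmas}

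We use the Hanson--Wright inequality \cite{RV} in the following form. Let $\xi$ be a row or column of an admissible matrix, let $\xi_1$ be an independent one, and let $A$ be independent of both. Then w.o.p.
\begin{equation}\label{HW}
|\xi^*A\xi-\av A|+|\xi^*A\xi_1|\lesssim L^2\|A\|_{\rm HS}/n .
\end{equation}
The rows of $X$ are denoted $\xi_i^*$. Estimates that hold w.o.p.\ for each value of a parameter will be extended to all values by a polynomially fine net. In each case the quantities involved have polynomially bounded derivatives.

\subsection{Two preliminary estimates}

The first uses the net argument of \cite{LPRT}.

\begin{lem}\label{lem:cond}
Let $X$ be admissible, with the liberties allowed to a leftmost factor and with up to two further rows deleted. Let $V\subset\mathbb C^n$ be a fixed subspace of dimension at most $(1-\varepsilon)n$. With probability at least $1-e^{-cn}$, we have $\|X\|\le C$ and $\|Xv\|\ge c\|v\|$ for all $v\in V$.
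\end{lem}

\begin{proof}
The norm bound is standard. Discard the rows that contain a vanishing entry. For a fixed unit vector $v$, Bernstein's inequality gives $\mathbb P(\|Xv\|\le\frac12)\le e^{-cn}$. A union bound over a net shows that, for a small constant $\varrho$, we have $\|Xv\|\ge\frac14$ for all unit vectors within distance $\varrho$ of a vector with at most $\varrho n$ nonzero coordinates.

Let $v$ be any other unit vector. Apart from the $\lfloor\varrho n\rfloor$ largest, its coordinates are $O(n^{-1/2})$ and have $\ell^2$ norm at least $\varrho$. Condition on the columns corresponding to the largest coordinates. For fixed $t>0$ and large $n$, the central limit theorem in $\mathbb C$ gives $\mathbb P(\sqrt n|(Xv)_i|\le t)\le Ct^2$, with $C$ independent of $t$. If $\|Xv\|\le t$, then at least $(1-\varepsilon/2)n$ coordinates satisfy $\sqrt n|(Xv)_i|\lesssim t$. This has probability at most $(Ct^2)^{(1-\varepsilon/2)n}$. The set of such $v$ in $V$ has a $ct$-net of size $(C/t)^{2(1-\varepsilon)n}$. The union bound is $(Ct^\varepsilon)^n$, and we take $t$ small.
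\end{proof}

\begin{lem}\label{lem:macro}
For an admissible product of $m\le\Lambda n$ factors, w.o.p.\ for all $x\ge-\Lambda m$,
\[
\#\{i:x_i>x\}=n(1-e^{x/m})_++O(n\varpi),\qquad \varpi=m^{-1/2}+Ln^{-1/4}.
\]
\end{lem}

\begin{proof}
We may assume that $\varpi$ is small and, by interlacing, that all factors are square with no vanishing entries. Let $k\le(1-\varepsilon)n$ with $\varepsilon=e^{-\Lambda}/2$. Put $D_k=x_1+\dots+x_k$ and $A_k=\sum_{l<k}\log(1-l/n)$. Let $Q$ be an $n\times k$ isometry. By successive QR decompositions, $\det(Q^*Y^*YQ)$ is a product of $m$ determinants of matrices $H=Q_1^*X^*XQ_1$. In each of them $X$ is one factor, and the isometry $Q_1$ depends only on the earlier factors.

By Cauchy--Binet, $\E\det H\le Ce^{A_k}$. Since $e^{D_k}$ is at most the sum of the $k\times k$ principal minors of $Y^*Y$, Markov's inequality gives $D_k\le mA_k+O(n)$ w.o.p.

For the lower bound put $s(r)=n^{-1}\tr(H+r)^{-1}$, $r\ge0$. By Lemma~\ref{lem:cond}, $\|(H+r)^{-1}\|\lesssim(1+r)^{-1}$, also after one row of $X$ is deleted. The Sherman--Morrison formula and \eqref{HW} give
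\[
\frac s{1+s}+rs=\frac kn+O\Big(\frac{L^2}{\sqrt n\,(1+r)}\Big).
\]
The left side has $s$-derivative $\gtrsim1+r$ for bounded $s$. So $s(r)$ is within $O(L^2n^{-1/2}(1+r)^{-2})$ of a function that depends only on $r,k,n$. Thus $\log\det H=\int_0^\infty(k/(1+r)-ns(r))\ud r$ is within $O(L^2\sqrt n)$ of a number that does not depend on the law of $X$. For Ginibre $X$, $n^k\det H$ is a product of independent Gamma variables with parameters $n,\dots,n-k+1$. So this number may be taken to be $A_k$.

Since $D_k\ge\log\det(Q^*Y^*YQ)$, we get $|D_k-mA_k|\lesssim mn\varpi^2$. Taking differences over blocks of length $\lceil\varpi n\rceil$ gives $x_k=m\log(1-k/n)+O(m\varpi)$ for $2\varpi n\le k\le(1-\varepsilon-2\varpi)n$. The lemma follows.
\end{proof}

\subsection{Proof of Lemma \ref{lem:local}}

\paragraph{Norm bounds.}
We use two kinds of minors $Y^\circ$. A \emph{row minor} deletes at most two rows of $X$, and its matrix $\bG^\circ$ is formed with $B_0=B$. A \emph{column minor} sets at most two rows of $X'$ to zero, and its matrix $\bG^\circ$ is formed with $B_0=B'$ in place of $B$. The product $Y$ itself counts as a minor of both kinds. In each case $Y^\circ=TB_0$ with $T$ independent of $B_0$.

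Let $r_0=e^{-(\Lambda+1)M}$, so that $r_0\le e^{-M}|z|$ on $\mathcal D$. We claim that w.o.p.
\begin{equation}\label{J}
B_0^*B_0\lesssim Y^{\circ*}Y^\circ+r_0 .
\end{equation}
For bounded $M$ this follows from $\|B_0\|\lesssim1$. Otherwise, by Lemma~\ref{lem:macro}, the spectral subspace $V$ of $B_0B_0^*$ above $r_0$ has dimension at most $(1-c)n$. Lemma~\ref{lem:cond}, used once or twice, gives $\|T\|\lesssim1$ and $\|Tv\|\gtrsim\|v\|$ on $V$. Write $B_0y=v_1+v_2$ with $v_1\in V$ and $v_2\perp V$. Then $\|v_2\|^2\le r_0\|y\|^2$ and $\|v_1\|\lesssim\|Y^\circ y\|+\|v_2\|$, which proves \eqref{J}.

By \eqref{J}, $\bG^\circ+\diag(0,I)=J(Y^{\circ*}Y^\circ+r_0)R^\circ J^*$ with $\|J\|\lesssim1$. For $\eta\le1$, the function $(\lambda+r_0)/(\lambda-z)$ has modulus $O(1/\eta)$ and squared modulus $O(1+P_\eta/\eta)$. Its imaginary part is $O(P_\eta+\eta e^{-M})$. Here $P_\eta=P_\eta(x-\log\lambda)$. For $\eta\ge1$ it is bounded. Hence
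\begin{equation}\label{norms}
\|\bG^\circ\|\lesssim1/\eta,\qquad \|\bG^\circ\|_{\rm HS}\lesssim n\Psi(1+a)^{1/2},\qquad \av{\Im\bG^\circ}\lesssim\bar a .
\end{equation}
Two minors of the same kind have blocks $\cG^\circ$ that differ by a matrix of bounded rank and norm $O(1/\eta)$. So their normalized traces differ by $O(\Psi^2)$, also after multiplication by a matrix of bounded norm.

\paragraph{Rows.}
Let $Z$ consist of one or two rows of $X$, and let $\cG^\circ$ belong to the corresponding row minor. The corresponding block of $G$ is $(1+Z\cG^\circ Z^*)^{-1}$. By \eqref{HW} and \eqref{norms},
\begin{equation}\label{row}
Z\cG^\circ Z^*=\av\cG+O\big(L^2\Psi(1+a)^{1/2}\big),\qquad
\Im\frac1{G_{ii}}=\av{\Im\cG^\circ}+O\big(L^2\Psi\av{\Im\cG^\circ}^{1/2}\big).
\end{equation}
Since $Y^\circ R^\circ Y^{\circ*}=X^\circ\cG^\circ X^{\circ*}$ and $\|X^\circ\|\lesssim1$, we have $\av{\Im\cG^\circ}\gtrsim a-O(\Psi^2)$. If $a\ge1$, it follows that $|G_{ii}|\lesssim1/a$, and averaging over $i$ gives $a\lesssim1/a+n^{-1/2}$. Hence $a\lesssim1$; this device comes from \cite{ESY}. Integrating \eqref{ward} from $\eta=\pi$, where everything is bounded, gives $|g|+|\av{\cG^\circ}|\lesssim L$ for minors of both kinds.

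If $|1+\av\cG|\ge L^{-2}$, then \eqref{row} gives
\[
G_{ii'}=\frac{\delta_{ii'}}{1+\av\cG}+O_\prec(\Psi),\qquad g=\frac1{1+\av\cG}+O_\prec(\Psi).
\]
As $C_1$ is large, this implies $|1+\av\cG|\gtrsim1/L$. At $\eta=\pi$ we have $1+\av\cG\ge1$, so by continuity these estimates hold on all of $\mathcal D$. They prove the statements on $g$ and $G$ in (a), and give $\av\cG=g^{-1}-1+O_\prec(\Psi)$. They also give $\Im\bG_{ii}=|G_{ii}|^2\,\xi_i^*\Im\cG^\circ\xi_i\prec\bar a$.

\paragraph{Columns.}
Fix $j\ne j'$. Let $c_j,c_{j'}$ be the corresponding columns of $X$ and $r_j^*,r_{j'}^*$ the corresponding rows of $X'$. Then
\[
Y=Y^\circ+(c_jr_j^*+c_{j'}r_{j'}^*)B',
\]
and the column minor $Y^\circ$ is independent of these four vectors. Apply \eqref{pert} with
\[
U=\diag(B'^*,I)\,\mathcal V,\qquad \mathcal V=\begin{pmatrix}r_j&r_{j'}&0&0\\0&0&c_j&c_{j'}\end{pmatrix},\qquad \Theta=\begin{pmatrix}0&I_2\\I_2&0\end{pmatrix}.
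\]
Then $m=\mathcal V^*\bG^\circ\mathcal V$, and the upper left $2\times2$ block of $\hat m$ is the block of $\cG$ with indices $j,j'$. By \eqref{HW} and \eqref{norms},
\begin{equation}\label{m}
m=m_0+O_\prec(\Psi),\qquad m_0=\diag(p^\circ,p^\circ,-g^\circ,-g^\circ),\qquad p^\circ=\av{\cG^\circ}.
\end{equation}
For $\eta\le1$ we also have $\Im m\prec\bar a$, and so $\eta m'\prec\bar a$ by \eqref{ward}. Up to $O(\Psi^2)$ we may replace $g^\circ$ by $g$, and $p^\circ$ by $p=\av{B'RB'^*}$, which does not depend on $j,j'$.

If $|1+pg|\ge L^{-3}$, then $W\prec1$ and
\[
\cG_{jj}=\frac p{1+pg}+O_\prec(\Psi),\qquad \cG_{jj'}\prec\Psi .
\]
Averaging over $j$ gives $p/(1+pg)=\av\cG+O_\prec(\Psi)=O(L)$. Therefore $1/(1+pg)=1-gp/(1+pg)=O(L^2)$. At $\eta=\pi$ we have $1+pg\ge1$, so continuity again extends these estimates to $\mathcal D$. This completes (a). By \eqref{pert}, $\Im\cG_{jj}\prec\bar a$. Together with the bound on $\Im\bG_{ii}$, positivity and \eqref{ward}, this proves (b).

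\paragraph{Proof of (c).}
We use the leave-one-out expansion of \cite{BS}. Let $1/n\le|y|\le n$ and $\eta-\pi\le\arg y\le0$. Put $A=z(z-yB^*B)^{-1}$ and $\tilde A=z(z-yBB^*)^{-1}$. Both have norm $\lesssim1/\min(1,\eta+|\arg y|)$. From $I=Y^*YR-zR$ and the Sherman--Morrison formula,
\[
\av A=\frac1n\sum_iG_{ii}\,\xi_i^*\cG^{\circ}\tilde A\xi_i-z\av{RA}=\av{RA(gB^*B-z)}+O_\prec(\Psi\|A\|),
\]
where $\cG^\circ$ omits row $i$. In the second step we used \eqref{HW}, \eqref{norms} and $\av{\cG\tilde A}=\av{RAB^*B}$. This holds simultaneously for all $y$, so we may take $y=g$. The main term then equals $-z\av R=g$. This argument and the paragraph on rows do not involve $X'$, so they apply for $M=1$ too.

\paragraph{Proof of (d).}
By Lemma~\ref{lem:macro}, $B^*B$ has $O_\prec(nM^{-1/4})$ eigenvalues whose logarithms are within $L^2$ of $x$. (This is trivial if $M\le L^2$.) The other eigenvalues contribute $O(e^{-L^2/2})$ to the imaginary part of the main term in (c). Since $|\arg g|\gtrsim a/L$, imaginary parts in (c) give $a^2\prec M^{-1/4}+\Psi$. Thus $\bar a\prec\vartheta$.

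At $\eta=\pi$, Lemma~\ref{lem:macro} gives $g=1-\alpha(x)+O_\prec(M^{-1/4})$. There also $\bG_{ji}=G_{ii}\,e_j^*\cG^\circ\xi_i\prec n^{-1/2}$ and $\bG_{ij}=\overline{\bG_{ji}}$. Now integrate \eqref{ward} down to height $\eta$, using (b) and $\bar a\prec\vartheta$.\qed

\subsection{Proof of Lemma \ref{lem:dec}}

We keep the notation of the paragraph on columns. Put $W_0=(1+m_0\Theta)^{-1}$ and $\tilde W_0=(1+\Theta m_0)^{-1}$. By \eqref{pert} and \eqref{m},
\[
\cG'_{jj'}=(W_0m'\tilde W_0)_{12}+O_\prec(\Psi\bar a/\eta),\qquad h-h^\circ\prec\bar a/\eta .
\]
In particular $S-S^\circ\prec\fa\prec\theta$. Hence w.o.p.
\[
F_1(S)\int\cG'_{jj'}\ud\nu=F_1(S^\circ)\int(W_0m'\tilde W_0)_{12}\ud\nu+O(L^C\theta\fa).
\]
Let $\Omega^\circ$ be the event that \eqref{J} holds and that $W_0,\tilde W_0$ have norm at most $L^C$ on $\supp\nu$. It holds w.o.p.\ and is determined by $(Y^\circ,B')$. On $\Omega^\circ$ the main term has a polynomially bounded second moment. So we may replace $1_\Omega$ by $1_{\Omega^\circ}$ at a cost $O(n^{-10})$.

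The matrices $W_0,\tilde W_0$ do not couple the coordinates $1,3$ with $2,4$. Thus $(W_0m'\tilde W_0)_{12}$ is a bilinear form in $(\bar r_j,\bar c_j)$ and $(r_{j'},c_{j'})$, with coefficients determined by $(Y^\circ,B')$. These vectors are independent and centred, so its conditional expectation is zero.\qed

\subsection{Proof of Lemma \ref{lem:gauss}}

\paragraph{Proof of (a) and (b).}
The scheme is that of \cite{LWZ}, with the phase function used in \cite{ABK}. By the reflection formula,
\[
\Phi(s)=\pm\pi^{-1}e^{V(s)}\sin\pi s,\qquad V(s)=(M+1)\log\Gamma(s+1)+\log\Gamma(n-s)-Ms\log n .
\]
Here primes denote $\partial_s$. We have $\Re\psi'(\frac12+iy)=\pi^2/(2\cosh^2\pi y)>0$, so $\Re\psi'>0$ on $\Re s\ge\frac12$ by the minimum principle. Hence $\Re V''>0$ in the strip $-\frac12\le\Re s\le n-\frac12$. In this strip $\Re V$ is convex on horizontal lines and concave on vertical lines.

For $\varepsilon n/2\le\Re s\le(1-\varepsilon/2)n$ and $|\Im s|\le n$, Stirling's formula gives
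\[
V'(s)=M\log(s/n)+O(1),\qquad V''(s)=(M/s)(1+O(1/M)),\qquad \Re V''\asymp\delta .
\]
By Rouch\'e's theorem, $V'(s_0)=x+i\pi$ has a solution $s_0=\sigma+i\tau=ne^{x/M}+O(n/M)$. Integrating $\Re V''$ vertically gives $\tau=(\pi\sigma/M)(1+O(1/M))\asymp1/\delta$. Also $\mathrm ds_0/\mathrm dx=O(1/\delta)$.

Write the sum in \eqref{kernel} as an integral over the boundary of the rectangle $-\frac12\le\Re t\le n-\frac12$, $|\Im t|\le\tau$. Accounting for the pole at $t=s$ gives
\[
K_n(x,y)=\int_{\bar s_0}^{s_0}e^{(x-y)s}\frac{\ud s}{2\pi i}+\int_{\Re s=\sigma}\frac{\ud s}{2\pi i}\oint\frac{\ud t}{2\pi i}\,\frac{\Phi(s)e^{-xs}}{\Phi(t)e^{-xt}}\,\frac{e^{(x-y)s}}{s-t}.
\]
Let $E_0=\exp(\Re V(s_0)-x\sigma+\pi\tau)$. Concavity and convexity give, for $v\ge0$ and $-\frac12\le u\le n-\frac12$,
\begin{align*}
|\Phi(s)e^{-xs}|&\lesssim E_0\exp\big(-c\min(\delta(v-\tau)^2,M|v-\tau|)\big),&s&=\sigma\pm iv,\\
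|\Phi(t)e^{-xt}|&\gtrsim E_0\exp\big(c\delta(u-\sigma)^2\big),&t&=u\pm i\tau .
\end{align*}
On the vertical sides of the rectangle, $|\sin\pi t|\ge1$ and $\Re V$ is smallest at the corners. Since $\tau\ll Mn$, we get $|\Phi(t)e^{-xt}|\ge E_0e^{cMn}$ there. Therefore
\[
e^{-(x-y)\sigma}K_n(x,y)=\frac{\sin\tau(x-y)}{\pi(x-y)}+O(\delta^{-1/2}).
\]
This proves (a). If $\delta\to0$ and $x,y=x_0+O(\delta)$, then $s_0(x)=s_0(x_0)+O(1)$ and $\tau=\pi\rho(1+o(1))$ by \eqref{bulkfacts}. This gives the sine kernel.

For Theorem~\ref{thm:crit}(a) we have $\kappa=0$ and $x_0=V'(j)$. Put $V_0(s)=V(j+s)-V(j)-x_0s$. Taking $\sigma=j$ in \eqref{kernel} gives
\[
e^{-j(x-y)}K_n(x_0+x,x_0+y)=\sum_{m=-j}^{n-1-j}e^{xm-V_0(m)}\int_{i\mathbb R}e^{V_0(s)-ys}\frac{\sin\pi(s-m)}{\pi(s-m)}\frac{\ud s}{2\pi i}.
\]
Here $V_0(s)\to\gamma s^2/2u$ locally uniformly, $V_0(m)\ge cm^2$, and $\Re V_0(iv)\le-c\min(v^2,n|v|)$. Dominated convergence gives $K^{\rm bulk}_{\gamma/u}$.

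\paragraph{Proof of (c).}
Let $1\le p\le1/\ell$ be an integer. Laplace inversion in \eqref{kernel} gives
\[
\E\sum_ie^{px_i}=\frac1{2\pi ip}\oint\frac{\Phi(t+p)}{\Phi(t)}\ud t=\frac1{2\pi ip}\oint\prod_{l=1}^pQ\Big(\frac{t+l}n\Big)\ud t,\qquad Q(y)=\frac{y^{M+1}}{y-1}.
\]
Integrate over the circle on which $y=(t+\frac{p+1}2)/n$ equals $1+e^{i\phi}/M$, $|\phi|\le\pi$. It encloses all the poles, since $p-1\le n/M$. The points $(t+l)/n$ are symmetric about $y$ and lie within $1/2M$ of it, where $(\log Q)''=O(M^2)$. So the product has modulus at most $|Q(y)|^pe^{Cp^3\delta^2}\lesssim|Q(y)|^p$. Also $|Q(y)|\le e^{x_+-c\phi^2}$. Hence
\[
\E\sum_ie^{p(x_i-x_+)}\lesssim\delta^{-1}p^{-3/2}.
\]
Finally, $P_\ell(y)\lesssim\sum_p\ell p^2e^{py}$ for all real $y$, where $p$ runs over the powers of $2$ in $[1,1/\ell]$. Thus
\[
\E[n\ell\,a(x+i\ell)]\lesssim\ell^2\delta^{-1}\sum_pp^{1/2}\lesssim\ell^{3/2}/\delta=1 .\tag*{\qed}
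\]

\section{Other regimes and models}\label{sec:final}

Our theorems cover every depth $M=O(n)$ in the bulk and at the soft edge, for square complex factors. We have not treated rectangular factors, the hard edge, energies between the bulk and the edges, or the regime $M/n\to\infty$, where Ginibre products have Gaussian rather than random-matrix fluctuations \cite{LWW}. Convergence at the soft edge is in the vague topology. To deduce the Tracy--Widom law for $x_1$ one also needs an upper tail bound, which we do not prove. For real entries our argument lacks two Gaussian inputs: the density bounds of Lemma~\ref{lem:gauss} and the determinantal formula for the corner.

\end{document}
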